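\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Leb}{Leb}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Pb}{\mathbf P}
\newcommand{\Eb}{\mathbf E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}

\begin{document}
\begin{center}
{\Large\bf Removing zero integrated Lyapunov exponents\\ by $C^2$ small perturbations}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that every conservative partially hyperbolic $C^2$ diffeomorphism is a $C^2$ limit of conservative diffeomorphisms whose integrated Lyapunov exponents are all nonzero and whose spectrum is simple almost everywhere. The center bundle may have any dimension, and no bunching, domination or integrability is required of it. The same holds in the $C^r$ topology for $r\le (k+3)/2$, where $k$ is the larger of the dimensions of the two strong bundles. As a consequence, nonuniform hyperbolicity is $C^2$ dense among stably ergodic partially hyperbolic diffeomorphisms.
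\end{abstract}

\section{Introduction}

Pesin theory gives a detailed description of a conservative system once its Lyapunov exponents are known to be nonzero. It is therefore a basic question whether zero exponents can be removed by a small perturbation. The answer may depend on the topology in which smallness is measured.

Shub and Wilkinson \cite{SW} removed the zero exponent of a particular skew product. Baraviera and Bonatti \cite{BB} localized their argument and showed that a $C^1$ small perturbation makes the sum of the integrated center exponents nonzero. Using also the theorem of Bochi and Viana \cite{BV}, Liang, Sun and Yang \cite{LSY} obtained this for each integrated exponent separately; see \cite{BFP} for the stably ergodic case. Avila, Crovisier and Wilkinson \cite{ACW1,ACW2} then proved that ergodicity and nonuniform hyperbolicity hold on a $C^1$ open and dense set of conservative partially hyperbolic $C^2$ maps. J.~Rodriguez Hertz \cite{RH} has announced the extension to all dominated splittings.

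All these general results use perturbations that are small only in the $C^1$ topology. The results we know in finer topologies concern special maps \cite{SW,R,D}, sufficiently regular invariant bundles \cite{SVV}, or bunched two-dimensional centers \cite{M,LMY}. There are two obstacles. A $C^2$ small perturbation in a ball of radius $\rho$ gains only about $\rho^2$ at each visit, and this can be hidden by the roughness of the invariant bundles. Moreover, the theorem of Bochi and Viana, which reduces individual exponents to sums over dominated bundles, is a $C^1$ result. In this paper we overcome both obstacles in the $C^2$ topology.

Let $M$ be a closed connected manifold of dimension $d$ with a smooth volume $\omega$ of total mass one. Let $\Diff^r_\omega(M)$ be the space of $C^r$ diffeomorphisms preserving $\omega$, with the usual H\"older meaning when $r$ is not an integer. We write $\lambda_1(g,x)\ge\dots\ge\lambda_d(g,x)$ for the Lyapunov exponents of $g$, and
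$$\bar\lambda_j(g)=\int_M\lambda_j(g,x)\,d\omega(x)$$
for the {\bf integrated exponents}. We say that $g$ has {\bf simple spectrum} if its $d$ exponents are distinct at almost every point.

We say that $f$ has a {\em strong unstable bundle} $E^u\neq0$ if there is a continuous invariant splitting $TM=E^u\oplus E^{cs}$ such that, for some metric,
$$\|Df\,v\|>\max\{1,\|Df\,v'\|\}$$
for all unit vectors $v\in E^u(x)$ and $v'\in E^{cs}(x)$. The map $f$ is {\em partially hyperbolic} if there is an invariant splitting $TM=E^u\oplus E^c\oplus E^s$ into nontrivial bundles such that $E^u$ is a strong unstable bundle for $f$ and $E^s$ is one for $f^{-1}$. The set of such maps in $\Diff^r_\omega(M)$ is denoted by $\mathcal{PH}^r_\omega(M)$.

\begin{Thm}\label{main}
Let $f\in\mathcal{PH}^r_\omega(M)$, where
$$1\le r\le\tfrac12\big(\max\{\dim E^u,\dim E^s\}+3\big).$$
Then every $C^r$ neighborhood of $f$ contains a map $g\in\mathcal{PH}^r_\omega(M)$ with simple spectrum such that
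$$\int_M\lambda_j(g,x)\,d\omega(x)\ne0\qquad\text{for all }1\le j\le d.$$
In particular, the value $r=2$ is allowed for every partially hyperbolic diffeomorphism.
\end{Thm}

The exponents of an ergodic map equal its integrated exponents almost everywhere. Hence we get the following.

\begin{Cor}\label{cor}
Let $f$ and $r$ be as in Theorem \ref{main}, and suppose that all maps in a $C^r$ neighborhood of $f$ are ergodic. Then $f$ is a $C^r$ limit of ergodic diffeomorphisms whose exponents are distinct and nonzero almost everywhere.
\end{Cor}

By \cite{BW}, the corollary applies to stably accessible, center bunched $C^2$ maps. According to the announcements reported in \cite[\S1.3]{RH}, its hypothesis holds on a dense subset of $\mathcal{PH}^2_\omega(M)$. We do not use these announcements.

Only one strong bundle is needed in the proof. We deduce Theorem \ref{main} from the next statement.

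\begin{Thm}\label{general}
Let $f\in\Diff^{1+\beta}_\omega(M)$, $0<\beta\le1$, have a strong unstable bundle of dimension $u\le d-2$, and put $r_0=(u+3)/2$. Then there is $h\in\Diff^{r_0}_\omega(M)$, arbitrarily $C^{r_0}$ close to the identity, such that $h\circ f$ has simple spectrum and all its integrated exponents are nonzero.
\end{Thm}

One would like Theorem \ref{main} to hold for all $r\le\infty$. We do not prove this. The final remark explains where the bound on $r$ is used.

The proof has two steps. In Section 2 we compose $f$ with one random diffeomorphism that has independent components at all scales. The resulting map has simple spectrum, and its exponents are determined very accurately by short orbit segments. In Section 3 we compare two local twists which move points according to the same law but have different derivatives. The effect of moving points, which we cannot estimate, cancels in the comparison. What remains is the second order effect found in \cite{SW,BB}.

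Several other ideas are borrowed. Varying a parameter that an orbit meets only once is a standard device in \cite{T,KH}. Lemma \ref{matrix} is a variant of a theorem of Bednarski, DeWitt and Quas \cite{BDQ}, who also work with three-step flags. Estimate \eqref{three} is the simplest case of the avalanche principle \cite{GS}, and the partitions in Lemma \ref{cubes} imitate the dyadic cubes of \cite{Ch}.

\section{Random perturbations and the simple spectrum}

From now on $f$ is as in Theorem \ref{general}. The letters $C,c$ denote positive constants that may change from line to line. They may depend on $f$ and on the number $\tau$ introduced below, but not on times or scales. When the map $g$ is understood we write $x_t=g^tx$.

\subsection{Unstable discs}

Take a continuous metric as in the definition with $E^u\perp E^{cs}$, and put $J(x)=|\det Df|_{E^u(x)}|$. Then $\|Df(x)\|\le J(x)$. Fix $\mu,\Lambda>0$ such that $\|Df^{\pm1}\|<e^\Lambda$ and $\|Df\,v\|>e^{2\mu}\max\{1,\|Df\,v'\|\}$ for unit vectors $v\in E^u$, $v'\in E^{cs}$. Define $\gamma$ and choose $\alpha$ by
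\begin{equation}\label{alpha}
\gamma=u+1+\frac{\mu}{4\Lambda},\qquad u+1<2\alpha<\gamma .
\end{equation}
Then $2\le r_0<1+\alpha$ and $2\alpha<\gamma<d$.

Let $\eta>0$ be small in terms of $\mu$ and $\Lambda$. Let $\cN$ be the set of maps $h_1\circ f\circ h_2$, where $h_1,h_2$ are conservative and lie in a small $C^2$ neighborhood of the identity. Replace the metric by a nearby smooth one, and choose a narrow cone field around $E^u$ and a small $\delta_0>0$. We can arrange the following for all $g\in\cN$.
\begin{itemize}
\item The cone field is invariant, its vectors are expanded by at least $e^\mu$, and $\|Dg^{\pm1}\|\le e^\Lambda$.
\item If $\dist(x,z)\le10\delta_0$, then $\|Dg(x)\|\le e^\eta J(z)$, and the Jacobian of $Dg(x)$ on any $u$-plane in the cone is at least $e^{-\eta}J(z)$.
\end{itemize}

Fix a finite atlas of volume preserving charts. A {\em flat disc} is an affine $u$-disc in one of them which is tangent to the cone field and has a fixed radius much larger than $\delta_0$. Choose measurably a flat disc $D(z)$ centered at each $z\in M$.

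We use the following standard consequences of domination, uniformly for $g\in\cN$; see \cite[\S2]{ABV} and \cite[\S5]{HPS}. The iterates $g^tD$ of a flat disc have uniformly H\"older tangent spaces. At scales comparable to $\delta_0$ they are graphs of small slope, so intrinsic and ambient distances almost coincide. The Jacobian of $g^t|_D$ has bounded distortion on any set whose image has bounded intrinsic diameter. Finally, the graph transform contracts:

\smallskip
\noindent{\bf (GT)} {\em Let $D_1,D_2$ be iterates of flat discs, both containing the intrinsic $3\delta_0$-ball around a common point $z$. Then there is a $C$-bi-Lipschitz embedding of the $\delta_0$-ball around $g^tz$ in $g^tD_1$ into the $2\delta_0$-ball around $g^tz$ in $g^tD_2$, which moves points by at most $Ce^{-\mu t}$.}
\smallskip

\begin{Lem}\label{cubes}
Let $g\in\cN$ and let $D$ be a flat disc. Up to any prescribed finite time there are successively finer partitions $\cQ_0,\cQ_1,\dots$ of a set containing the inner half of $D$ with the following properties. For $Q\in\cQ_t$, called a {\em cube of level $t$}, the set $g^tQ$ has intrinsic diameter at most $\delta_0$ and contains an intrinsic ball of radius $c$. If $P_Q$ is normalized Lebesgue measure on $Q$, then:
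\begin{enumerate}
\item $\dist(x_i,x'_i)\le\delta_0e^{-\mu(t-i)}$ for $x,x'\in Q$ and $0\le i\le t$;
\item $P_Q(\dist(x_t,z)\le s)\le Cs^u$ for $z\in M$, and $P_Q(\dist(x_t,x_i)\le s)\le Cs^u$ for $0\le i<t$;
\item for any points $z_0,\dots,z_{L-1}$,
$$P_Q\big(\dist(x_{t+i},z_i)\le3\delta_0\text{ for }0\le i<L\big)\le Ce^{\eta L}\prod_{i<L}J(z_i)^{-1}.$$
\end{enumerate}
\end{Lem}

\begin{proof}
Fix a large integer $q$ and put $\delta'=\delta_0e^{-\Lambda q}/4$. For each multiple $t$ of $q$, take a maximal $\delta'$-separated set in $g^tD$. At the last level use its Voronoi partition. Going backwards, attach each cube of level $t+q$ to the point of level $t$ nearest to the preimage of its center. If $q$ is large, the image of each resulting cube lies between the balls of radii $\delta'/4$ and $2\delta'$ around its center. Put $\cQ_t=\cQ_{q\lfloor t/q\rfloor}$ for other $t$, and discard the cubes of level $0$ near $\partial D$.

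Item 1 is backward contraction. By bounded distortion, $g^t_*P_Q$ has bounded density, which gives the first part of item 2. Suppose $x,x'$ both satisfy $\dist(x_t,x_i)\le s$. The intrinsic distance $l$ from $x_t$ to $x'_t$ then satisfies $l\le e^{\mu/2}(2s+e^{-\mu}l)$. So $l\le Cs$, which gives the second part. In item 3, any two of the points considered stay at intrinsic distance at most $7\delta_0$, by induction on $i$. Their image at time $t+L-1$ thus has bounded volume, and the lower bound on Jacobians concludes.
\end{proof}

By Fubini's theorem, $\omega(E)\le C\sup P_Q(E)$ for Borel sets $E$, the supremum being over cubes of level $0$ in flat discs. In particular
\begin{equation}\label{rec}
\omega\{x:\dist(x,g^tx)\le s\}\le Cs^u\qquad(t\ne0).
\end{equation}

Fix $s>0$, a finite set $Z\subset M$, and an integer $L$ with $\delta_0e^{-\mu L}\le s$. Call a time $t$ a {\em repetition} if $x_t$ is within $s$ of $Z\cup\{x_i:0\le i<t\}$. Call $Q\in\cQ_t$ {\em $q$-spread} if $P_Q(x_{t+L}\in B)\le q$ for all balls $B$ of radius $5s$. Every cube is $Cs^u$-spread.

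\begin{Lem}\label{repeat}
Let $Q\in\cQ_{t_0}$ and $0<\theta<1$. Suppose $(\#Z+t_0+n)q+Ls^u$ is small enough in terms of $\theta$. Let $E_t$ be the event that $t$ is a repetition and the cube of level $t-L$ containing $x$ is $q$-spread. Then the $P_Q$-probability that $E_t$ occurs for at least $\theta n$ times $t\in[t_0+L,t_0+n)$ is at most $CLe^{-\theta n/4L}$.
\end{Lem}

\begin{proof}
Let $E_t^*$ be the union of the cubes of level $t+L$ that meet $E_t$. On $E^*_t$, the point $x_t$ is within $3s$ of $Z$ or of an earlier point. A cube of level $t-L$ determines the points $x_i$, $i\le t-2L$, up to an error $s$. For the remaining values of $i$ we use Lemma \ref{cubes}(2). So the probability of $E_t^*$ on any cube of level $t-L$ is at most $(\#Z+t)q+CLs^u\le\theta/4$.

Let $Y$ count the occurrences of $E_t^*$ with $t$ in one residue class modulo $2L$. Successive conditioning gives $\int e^Y dP_Q\le(1+\theta/2)^{n/2L+1}$. Hence $P_Q(Y\ge\theta n/2L)\le Ce^{-\theta n/4L}$. Now sum over the classes.
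\end{proof}

\subsection{The random perturbation}

Let $G(z)=Uz+w$ be a volume preserving affine map of $\mathbb R^d$ close to the identity. There is a smooth conservative diffeomorphism $\Psi_G$, equal to $G$ on the unit ball and to the identity outside the ball of radius $2$, with $\|\Psi_G-\id\|_{C^k}\le C_k|G-\id|$. To construct it, write $G$ as the time-one map of an affine vector field $Y$ and cut off a primitive of $i_Y\mathrm{vol}$.

A {\em cell of scale $s$} is a ball $W$ of radius $2s$ in a chart. Its {\em core} is the concentric ball of radius $s/2$. A parameter $G_W$ defines a diffeomorphism supported in $W$, namely $\Psi_{G_W}$ rescaled by $s$. A {\em layer} is a family of disjoint cells of the same scale. For each small dyadic $s$ fix $n_0$ layers of scale $s$, with $n_0$ independent of $s$, such that every point is within $s/4$ of the center of one of their cells. Cells in different layers are regarded as different.

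Fix a small $\tau>0$ and put $\eps_s=\tau s^\alpha$. Choose all the parameters independently. For a cell of scale $s$, the matrix $U$ is Haar-uniform in the $\eps_s$-ball around $I$ in $SL(d,\mathbb R)$, and $w$ is independently uniform in the ball of radius $10d\eps_s$. Let $H$ be the composition of all layers, coarser ones acting first. A layer of scale $s$ is $O(\tau s^{1+\alpha-r_0})$-close to the identity in $C^{r_0}$. So the composition converges, and $\|H-\id\|_{C^{r_0}}=O(\tau)$. Each point meets at least one core while passing through the layers of a given scale.

In the rest of this section
$$g=H\circ f\circ h'\in\cN ,$$
where $h'$ is any fixed conservative map $C^2$ close to the identity. The law of $H$ is denoted by $\Pb$. {\em All estimates are uniform in $h'$.}

We say that step $t$ of an orbit {\em enters} $W$ if the image of $x_t$ under the factors of $g$ preceding the layer of $W$ lies in $W$. These partial compositions are uniformly bi-Lipschitz. So there is $C_0$ such that $\dist(x_t,x_{t'})\le C_0s$ whenever steps $t$ and $t'$ enter the same cell of scale $s$. We call $t$ {\em $s$-isolated} in a set of times if $\dist(x_t,x_{t'})>C_0s$ for all other $t'$ in this set. Note that an orbit does not depend on $G_W$ until it enters $W$.

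Fix $1\le p<d$. For $t\le t'$ put
$$\ell[t,t']=\log\|\wedge^pDg^{t'-t}(x_t)\| .$$
We also need {\em broken orbits}. They are given by two points $x,\tilde x$ and a linear map $S:T_xM\to T_{\tilde x}M$ with $\|S^{\pm1}\|\le C$. We then put $x_t=g^tx$ for $t<0$ and $x_t=g^t\tilde x$ for $t\ge0$. The quantities $\ell[t,t']$ are defined by the product of the derivatives at steps $t,\dots,t'-1$, with $Dg(\tilde x)S$ used at step $0$.

\begin{Lem}\label{resample}
Let $s$ be a small dyadic number.
\begin{enumerate}
\item Fix $x$, times $0\le t<m$, a Borel set $B$, and finitely many other initial points with their orbit segments. Let $Y\ge0$ depend only on these segments and on the steps of $x$ before $t$, derivatives included. Let $I$ be the event that $t$ is $s$-isolated in $[0,m)$ and $x_t$ is more than $C_0s$ away from the other segments. Then
$$\Eb\big[Y\,1_I\,1_{\{x_m\in B\}}\big]\le Cs^{-(1+\alpha)d}\,\omega(B)\,\Eb Y.$$
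\item Fix $x,\tilde x,S$ and $t<0<t'$. Then
$$\Pb\big(\ell[t,0]+\ell[0,t']-\ell[t,t']>\kappa,\ \ 0\text{ is $s$-isolated in }[t,t')\big)\le Cs^{-C}e^{-c\kappa}.$$
\end{enumerate}
\end{Lem}

\begin{proof}
1. For a cell $W$ of scale $s$, let $E_W$ be the event that step $t$ meets the core of $W$, while neither the earlier steps nor the other segments enter $W$. Then $Y1_{E_W}$ does not depend on $G_W$, and $\sum_W1_{E_W}\le n_0$. Fix all other parameters. The exit point from $W$ has density at most $C(s\eps_s)^{-d}$. If no later step enters $W$, then $x_m$ is the image of this exit point under a volume preserving map that does not depend on $G_W$. Summing over $W$ gives the bound.

2. In the same way, fix a cell $W$ whose core is met at step $0$, and fix all other parameters. The pair formed by the exit point and the matrix $U$ has density at most $Cs^{-C}$. Given the exit point, the full product is $A_2UA_1$, where $A_1,A_2$ do not depend on $U$. The norms of $\wedge^pA_1$ and $\wedge^pA_2$ are comparable to $e^{\ell[t,0]}$ and $e^{\ell[0,t']}$. For suitable unit decomposable $p$-vectors $v,v'$,
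$$\|\wedge^p(A_2UA_1)\|\ge\|\wedge^pA_2\|\,\|\wedge^pA_1\|\,|\langle(\wedge^pU)v,v'\rangle| .$$
The functions $U\mapsto\langle(\wedge^pU)v,v'\rangle$ form a compact family of polynomials, none of which vanishes identically on $SL(d,\mathbb R)$. By the Remez inequality, the set where one of them is below $Ce^{-\kappa}$ in modulus has Haar measure at most $Ce^{-c\kappa}$ in a fixed neighborhood of $I$.
\end{proof}

Take $s$ of order $e^{-c'\kappa}$ with $c'$ small, and use \eqref{rec} and the invariance of $\omega$. For true orbits and $t_1\le t_2\le t_3$ we obtain
\begin{equation}\label{angle}
(\Pb\times\omega)\big(\ell[t_1,t_2]+\ell[t_2,t_3]-\ell[t_1,t_3]>\kappa\big)\le C(1+t_3-t_1)e^{-c\kappa}.
\end{equation}

\subsection{Unstable discs spread in all directions}

The next lemma replaces the exponent $u$ of Lemma \ref{cubes}(2) by almost $d$.

\begin{Lem}\label{spread}
Given $\nu>0$, there is $0<c_\nu<1$ with the following property. For small $s$ put $L=\lceil s^{-c_\nu}\rceil$ and $L'=\lceil2\Lambda/\mu\rceil L$. Then one can define, for each $g$, a set of {\em good} points such that:
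\begin{enumerate}
\item $\Pb(z\text{ is not good})\le e^{-L}$ for every $z\in M$;
\item a cube of level $t\ge L'$ that contains a point $x$ with $x_{t-L'}$ good is $Cs^{d-\nu}$-spread.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $\Sigma$ be the set of $x\in D(z)$ with $\dist(x_i,z_i)\le2\delta_0$ for $0\le i\le L'$. Let $J_z$ be the Jacobian of $g^{L'}|_{D(z)}$ at $z$. The set $\Sigma$ is covered by boundedly many cubes $Q$ of level $L'$, each with $J_z\Leb(Q)\le C$. Put
$$Y(B)=J_z\Leb\{x\in\Sigma: x_{L'+L}\in B\},$$
and call $z$ good if $Y(B)\le s^{d-\nu}$ for every ball $B$ of radius $6s$. Item 2 follows from (GT) and bounded distortion, because $Ce^{-\mu L'+\Lambda L}\le s$.

For item 1, fix a ball $B$ of radius $7s$ and an integer $1\le k\le L$. Write $Y(B)^k$ as an integral over points $x^1,\dots,x^k\in D(z)$. Fix $x^1,\dots,x^{k-1}$. Let $Z$ consist of their orbits and the orbit of $z$ up to time $L'+L$, so $\#Z\le CL^2$. Let $\zeta$ be a dyadic number of order $L^{-3}$.

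Apply Lemma \ref{repeat} to the cubes covering $\Sigma$, with radius $2C_0\zeta$, lag of order $\log L$, $q=C\zeta^u$ and $\theta=1/4$. For every $g$, outside a set of $x^k\in\Sigma$ of $J_z\Leb$-measure $Ce^{-\sqrt L}$, at most $L/3$ of the times in $[L',L'+L)$ are repetitions. A repetition is $C_0\zeta$-close to at most one of the remaining points. So some $t\in[L',L'+L)$ is $\zeta$-isolated in $[0,L'+L)$, with $x^k_t$ more than $C_0\zeta$ away from $Z$.

For each such $t$ apply Lemma \ref{resample}(1) to $x^k$, with the weight
$$J_z^k\,1_\Sigma(x^k)\prod_{i<k}1_\Sigma(x^i)\,1_B(g^{L'+L}x^i).$$
Integrating over the points $x^i$ and using $J_z\Leb(\Sigma)\le C$ gives
$$\Eb\,Y(B)^k\le C\big(L\zeta^{-(1+\alpha)d}s^d+e^{-\sqrt L}\big)\,\Eb\,Y(B)^{k-1}\le s^{d-\nu/2}\,\Eb\,Y(B)^{k-1},$$
provided $c_\nu$ is small. Thus $\Pb(Y(B)>s^{d-\nu})\le s^{\nu L/2}$. There is a family of $Cs^{-d}$ such balls $B$ that contains every ball of radius $6s$ in one of its members. Item 1 follows.
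\end{proof}

\subsection{Gaps between singular values}

We write $\sigma_1(A)\ge\dots\ge\sigma_d(A)$ for the singular values of $A$.

\begin{Lem}\label{matrix}
Let $U_1,\dots,U_N$ be independent and Haar-uniform in the $\eps$-ball around $I$ in $SL(d,\mathbb R)$, with $\eps$ small. Let $B_0,\dots,B_N$ be any invertible matrices and put $A=B_NU_N\cdots B_1U_1B_0$. Then
$$\Eb\big(\sigma_{p+1}(A)/\sigma_p(A)\big)^{1/2}\le Ce^{-c\eps^2N}.$$
\end{Lem}

\begin{proof}
Consider flags $F=(V_{p-1}\subset V_p\subset V_{p+1})$. They form a circle bundle over the space of pairs $(V_{p-1},V_{p+1})$. The derivative of a matrix $A$ along the fiber is
$$a(A,F)=|\det A|_{V_{p-1}}|\;|\det A|_{V_{p+1}}|\;|\det A|_{V_p}|^{-2}.$$
Put $\pi(A)\phi(F)=a(A,F)^{1/2}\phi(AF)$. Let $\|\phi\|$ be the supremum of the $L^2$ norms of $\phi$ on the fibers. Each $\pi(A)$ is an isometry for this norm. We claim that $\|\Eb\,\pi(U)\|\le1-c\eps^2$.

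Fix a fiber. Let $S_1,S_2$ act on the plane $V_{p+1}\cap V_{p-1}^\perp$ as the upper and lower unipotent matrices with off-diagonal entry $1/k$, where $k=\lceil4/\eps\rceil$. Let them act trivially on its orthogonal complement. The parabolic maps $S_1^k,S_2^k$ have no common invariant probability on the circle. By compactness, there is $c_0>0$ such that one of them moves any given probability by at least $c_0$ in total variation. Apply this to the density $|\phi|^2$, where $\phi$ has unit $L^2$ norm on the fiber. We get $\max_i\|\pi(S_i)\phi-\phi\|_{L^2}\ge c/k$. So the average of $\pi(I),\pi(S_1),\pi(S_2)$ has norm at most $1-c\eps^2$ on this fiber.

Let $U'$ be uniform in the $\eps/4$-ball and let $S$ be uniform in $\{I,S_1,S_2\}$. By invariance of Haar measure, the law of $U$ dominates $c$ times the law of $U'S$. Since $\pi(U'S)=\pi(S)\pi(U')$, the claim follows.

By independence, $\Eb\int a(A,F)^{1/2}dF\le C(1-c\eps^2)^N$. For at least half of the flags, $|\det A|_{V_i}|\ge c\,\sigma_1\cdots\sigma_i$ for both $i=p\pm1$. For these flags $a(A,F)\ge c\,\sigma_{p+1}/\sigma_p$.
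\end{proof}

\begin{Prop}\label{gap}
There is $0<b<1$ such that, for all $p$ and all large $n$,
$$(\Pb\times\omega)\Big(\log\frac{\sigma_p}{\sigma_{p+1}}\big(Dg^n(x)\big)\le n^b\Big)\le e^{-n^b}.$$
\end{Prop}

\begin{proof}
Choose $\nu>0$ with $2\alpha<d-2\nu$, and a dyadic $s$ with $n\asymp s^{-(d-2\nu)}$. Apply Lemmas \ref{spread} and \ref{repeat} with radius $C_0s$, $Z=\emptyset$, $q=Cs^{d-\nu}$ and $\theta=1/(20n_0)$. By invariance of $\omega$, all the points $x_t$, $t<n$, are good outside a set of measure $ne^{-L}$. Hence, outside a set of $(\Pb\times\omega)$-measure $e^{-n^c}$, there are at most $2\theta n$ repetitions in $[0,n)$.

Fix $x$ and the parameters at scales other than $s$. Reveal the parameters of scale $s$ in the order in which the orbit enters their cells. In rescaled coordinates, call a passage from a core point $y$ to $y'=Uy+w$ {\em central} if $|y'-y|\le(10d-1)\eps_s$. A step that is not a repetition enters only new cells of scale $s$. Its first passage through a core is therefore central with conditional probability at least $4/5$. By Azuma's inequality, outside an event of probability $e^{-cn}$, at most $0.3n$ of these passages are not central. Each repetition enters at most $n_0$ cells. So, outside the two exceptional sets, at least $n/2$ cells are entered exactly once and by a central passage. Call all cells with this property {\em selected}.

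Condition on the list of selected cells, on their exit points, and on the parameters of all other cells. These data determine the orbit. Replacing $w$ by the exit point in the selected cells, in order of time, is a triangular change of variables with constant Jacobian. A central exit point is compatible with every $U$ in the $\eps_s$-ball. Hence the matrices $U$ of the selected cells are conditionally independent and uniform. Lemma \ref{matrix} applies to $Dg^n(x)$ with $N\ge n/2$. Since $\eps_s^2n\asymp s^{2\alpha-d+2\nu}\ge n^c$, Markov's inequality concludes.
\end{proof}

For $t_1\le t_2<t_3\le t_4$ put
$$R(t_1,t_2,t_3,t_4)=\ell[t_1,t_4]-\ell[t_1,t_3]-\ell[t_2,t_4]+\ell[t_2,t_3].$$
Let $\Gamma$ be the value of $\log(\sigma_p/\sigma_{p+1})$ for the middle product, over $[t_2,t_3]$. Let
$$X_1=\ell[t_1,t_2]+\ell[t_2,t_3]-\ell[t_1,t_3],\qquad X_2=\ell[t_2,t_3]+\ell[t_3,t_4]-\ell[t_2,t_4].$$
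Normalize the $p$-th exterior powers of the three products to have norm one. The middle one is within $e^{-\Gamma}$ of a rank one map. So the norm of the triple product is $e^{-X_1-X_2}+O(e^{-\Gamma})$. Thus
\begin{equation}\label{three}
|R|\le Ce^{X_1+X_2-\Gamma}\quad\text{whenever the right side is small.}
\end{equation}
In all cases $|R|\le C(t_4-t_1)$. With \eqref{angle} and Proposition \ref{gap}, this gives
\begin{equation}\label{R}
\Eb\int|R(t_1,t_2,t_3,t_4)|\,d\omega\le C(t_4-t_1)^2e^{-c(t_3-t_2)^b}.
\end{equation}

Put $\Phi_m(g)=\int\ell[0,m]\,d\omega$ and $\cL_p(g)=\bar\lambda_1(g)+\dots+\bar\lambda_p(g)=\lim\Phi_m(g)/m$.

\begin{Prop}\label{simple}
Almost surely $g$ has simple spectrum. Moreover,
\begin{equation}\label{local}
\Eb\,\big|\cL_p(g)-(\Phi_m(g)-\Phi_{m-1}(g))\big|\le Ce^{-cm^b}.
\end{equation}
\end{Prop}

\begin{proof}
We have $\Phi_{m+1}-2\Phi_m+\Phi_{m-1}=\int R(0,1,m,m+1)\,d\omega$. So \eqref{local} follows from \eqref{R}.

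Also by \eqref{R}, almost surely $\sum_mm\int|R(0,1,m,m+1)|\,d\omega<\infty$ for every $p$. For any invariant set $Z$, the same identity over $Z$ then gives
$$\int_Z\ell[0,m]\,d\omega=m\int_Z(\lambda_1+\dots+\lambda_p)\,d\omega+O(1).$$
This is trivially true for $p=0$ and $p=d$ as well. Take $Z=\{\lambda_p=\lambda_{p+1}\}$ and combine the indices $p-1,p,p+1$. We find that $\int_Z\log(\sigma_p/\sigma_{p+1})(Dg^m)\,d\omega$ is bounded in $m$. By Proposition \ref{gap} and the Borel--Cantelli lemma, almost surely the integrand exceeds $m^b$ outside a set of volume tending to zero. Hence $\omega(Z)=0$.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{general}}

We will perturb in a ball of radius about $\rho$ and let $\rho\to0$. Put
$$T=\log\frac1\rho,\quad n=\lceil T^{2/b}\rceil,\quad N=\lceil\sqrt T\rceil,\quad T^-=\Big\lfloor\frac T{2\Lambda}\Big\rfloor,\quad T^+=\Big\lceil\frac T\mu\Big\rceil+1 .$$
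Then $e^{-cn^b}$ is smaller than any power of $\rho$. Fix a large constant $K\ge4d+8$ and a dyadic $\zeta\asymp n^{-K}$, and put $\delta=\zeta^{1/4}$. Call $z$ {\em separated} for $g$ if the points $g^iz$, $-T^-\le i\le T^+$, are pairwise more than $\delta$ apart.

\subsection{Close returns}

The exponent $u$ in \eqref{rec} is too small for our purpose. Near separated points it can be raised to $\gamma$.

\begin{Lem}\label{return}
Let $g=H\circ f\circ h'$ as before, $\rho\le s\le e^{-T^{b/5}}$ and $1\le m\le2n$. For small $\rho$,
$$(\Pb\times\omega)\big(\dist(x,x_m)\le s,\ \ x\text{ is within $s$ of a separated point}\big)\le s^\gamma .$$
\end{Lem}

\begin{proof}
Every fixed power of $n$ is $s^{-o(1)}$. By Lemma \ref{resample}(1), the part of the event where some time is $\zeta$-isolated in $[0,m)$ has measure at most $Cn\zeta^{-(1+\alpha)d}s^d\le s^\gamma/2$. We now bound the remaining part for each fixed $g$. The idea is that such a loop must follow a long piece of itself a second time.

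Put $S=\log(1/s)$ and $t^-=\lfloor S/2\Lambda\rfloor$. Let $t^+$ be the least integer with
$$\prod_{0\le i<t^+}J(x_i)\ge s^{-1+2\eta/\mu}.$$
Then $t^+\le S/\mu+1$. Let $z$ be a separated point within $s$ of $x$. By induction, for $0\le i\le t^+$,
$$\dist(x_i,z_i)\le s\prod_{l<i}e^\eta J(x_l)\le Cs^{\eta/\mu}.$$
For $-t^-\le i\le0$, both $z_i$ and $x_{m+i}$ are within $\sqrt s$ of $x_i$. So the points $x_i$, $-t^-\le i\le t^+$, are pairwise $\delta/2$ apart. This forces $m>t^-+t^+$. Indeed, otherwise we could find $i\in[-t^-,0]$ with $m+i\in[0,t^+]$.

Each $x_i$ with $-t^-\le i\le t^+$ is represented in the loop, by itself if $i\ge0$ and by $x_{m+i}$ if $i<0$. No time is isolated, and different representatives are far apart. Hence each such $x_i$ is within $2C_0\zeta$ of some $x_t$ with $t^+<t<m-t^-$.

Put $L=\lfloor\log(1/\zeta)/2\Lambda\rfloor$, which is smaller than $t^-$. Cut $[-t^-,t^+)$ into $q$ blocks of length $L$, starting at $i_1,\dots,i_q$, and a remainder shorter than $L$. We obtain times $t_1,\dots,t_q\in(t^+,m-t^-)$ with
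\begin{equation}\label{follow}
\dist(x_{t_k+l},x_{i_k+l})\le2C_0\sqrt\zeta\qquad(0\le l<L).
\end{equation}
Since $\sqrt\zeta\ll\delta$, the intervals $[t_k,t_k+L)$ are disjoint. They are contained in $(t^+,m)$.

Fix the value of $t^+$ and the times $t_k$. There are at most $CS(2n)^{q}$ choices, where $q\le(S/2\Lambda+S/\mu+1)/L$. By invariance of $\omega$, we may start the flat discs at time $-t^-$. Condition on a cube corresponding to time $t^+$ which meets the event, and let $x^*$ be a point of the intersection. On this cube, \eqref{follow} implies that $x_{t_k+l}$ is within $2\delta_0$ of $x^*_{i_k+l}$.

Enlarge the $k$-th of these conditions to a union of cubes corresponding to time $t_k+L$. This replaces $2\delta_0$ by $3\delta_0$. Apply Lemma \ref{cubes}(3) to the blocks in the order of the $t_k$, and then Lemma \ref{cubes}(2) at time $m$. The conditional probability is at most
$$C^{q+L}e^{\eta(t^-+t^+)}\,s^u\prod_{-t^-\le i<t^+}J(x_i^*)^{-1}\le C^{q+L}e^{\eta(t^-+t^+)}e^{-\mu t^-}s^{u+1-2\eta/\mu}.$$
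Since $\log(Cn)/L=O(1/K)$, the sum over all choices is at most
$$s^{\,u+1+\mu/2\Lambda-O(\eta)-O(1/K)-o(1)},$$
where the implied constants depend only on $\mu$ and $\Lambda$. For $\eta$ small and $K$ large this is at most $s^\gamma/2$.
\end{proof}

\subsection{The local perturbations}

Suppose that Theorem \ref{general} fails, and take $\tau$ small. The map $H\circ f\circ h'$ is conjugate to $(h'\circ H)\circ f$. So Proposition \ref{simple} gives the following.

\smallskip
\noindent$(*)$ {\em For every smooth conservative $h'$ sufficiently $C^{r_0}$ close to the identity, almost surely some integrated exponent of $H\circ f\circ h'$ vanishes.}
\smallskip

Put $g_0=H\circ f$. Its integrated exponents are almost surely distinct, and their sum is zero. So there are $1<j<d$ and $b_0>0$ such that the event
$$\mathcal A=\{\bar\lambda_j(g_0)=0,\ \ |\bar\lambda_i(g_0)|\ge b_0\text{ for }i\ne j\}$$
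has positive probability.

Let $y_0$ be uniformly distributed in a small closed ball inside one chart. We identify the tangent spaces in this chart with $\mathbb R^d$. Conditionally on $\mathcal A$, consider the law of the Oseledets splitting of $g_0$ at $y_0$, ordered by decreasing exponents. Fix a basis $e_1,\dots,e_d$ whose lines form a point in the support of this law, and let $e_i^*$ be the dual basis.

Let $V$ be the ball of radius $1/n$ around $y_0$. Let $y$ be uniform in the concentric ball of half the radius. We define two more perturbations, both independent of $H$.

\medskip\noindent{\bf A smoothing perturbation.}
Let $s_1$ be the largest dyadic number below $e^{-T^{b/4}}$, and let $C_1$ be a large constant. Take a new copy of all cells contained in $V$ whose scale $s$ lies in $[C_1\rho,s_1]$. Give them independent parameters $G$, with density proportional to
\begin{equation}\label{gauss}
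\exp\big(-T^2|G-\id|^2/\eps_s^2\big)\,1_{\{|G-\id|\le\eps_s\}}
\end{equation}
with respect to Haar measure. Here $|\cdot|$ is the Euclidean norm of the coefficients. Let $\tilde H$ be the composition of these layers. Given $y_0$, it is independent of $y$. From now on
$$g=g_0\circ\tilde H .$$

\medskip\noindent{\bf Two twists.}
Put $\xi=e_j^*+e_d^*$. Choose affine coordinates $z_1,\dots,z_d$ centered at $y$, with a fixed linear part, such that
$$\partial_{z_1}=e_j-e_d,\qquad\partial_{z_2}=e_1,\qquad dz_3=\xi .$$
Let $\Delta=\{|z|<\rho\}$. Fix a smooth radial function $\chi$ with $0\le\chi\le1$, supported in the unit ball and not identically zero. Put $\eps=\rho^\alpha T^{-3}$. For $\iota\in\{0,1\}$ and a uniform random phase $\theta$, let $h_{\theta,\iota}$ rotate the coordinates $(z_1,z_2)$ by the angle
$$\eps\,\chi(z/\rho)\sin(\theta+\iota z_3/\rho).$$
This map is conservative and supported in $\Delta$. Put $\hat g_\iota=g\circ h_{\theta,\iota}$. Since $r_0<1+\alpha$, the maps $\tilde H\circ h_{\theta,\iota}$ tend uniformly to the identity in $C^{r_0}$ as $\rho\to0$. So Section 2 and $(*)$ apply to $\hat g_\iota$.

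For $x\in\Delta$ with coordinates $z$, put
$$\vartheta=\theta+\iota z_3/\rho,\qquad t_0=\eps\chi(z/\rho)\cos\vartheta,\qquad v=\rho^{-1}\big(-z_2(e_j-e_d)+z_1e_1\big).$$
Both $\xi$ and the differential of $\chi(z/\rho)$ vanish on $v$. A direct computation then gives
\begin{equation}\label{twist}
h_{\theta,\iota}(x)=h_{\vartheta,0}(x),\qquad Dh_{\theta,\iota}(x)=Dh_{\vartheta,0}(x)\,(I+\iota t_0\,v\otimes\xi).
\end{equation}
For each $x$ and both values of $\iota$, the phase $\vartheta$ is uniform. So the two twists move $x$ according to the same law.

Let $x$ be uniform in $\Delta$, let $\vartheta$ be uniform, and put $\tilde x=h_{\vartheta,0}(x)$. Consider the broken $g$-orbit given by $x$, $\tilde x$ and $S=Dh_{\vartheta,0}(x)(I+t\,v\otimes\xi)$. Write $\ell_t[\cdot,\cdot]$ for its logarithmic norms, omitting $t$ when step $0$ is not involved.

The symbols $\Pb$ and $\Eb$ now refer to all the random choices. Given $y_0$, $H$ and $\tilde H$, each point of the broken orbit has density at most $Cn^d$ with respect to $\omega$.

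\medskip\noindent{\bf A weight.}
Let $\eta_1>0$ be small; it is fixed in Lemma \ref{mainterm}. Call $(y,y')\in V\times V$ {\em admissible} if the following two conditions hold.
\begin{enumerate}
\item[(i)] The points $g_0^iy$ for $-T^-\le i<0$ and $g_0^iy'$ for $0<i\le T^+$ lie outside the doubled ball $2V$. These points and $y$ are pairwise more than $2\delta$ apart.
\item[(ii)] Let $p\in\{j-1,j\}$. After normalization, $\wedge^pDg_0^N(g_0^{-N}y)$ is $\eta_1$-close to a rank one map whose image is spanned by $e_1\wedge\dots\wedge e_p$. After normalization, $\wedge^pDg_0^N(y')$ is $\eta_1$-close to a rank one map with the same kernel as $e_1^*\wedge\dots\wedge e_p^*$.
\end{enumerate}
Admissibility does not involve $\tilde H$. Take the indicator function of the $\rho/2$-neighborhood of $\{y':(y,y')\text{ is admissible}\}$, and mollify it at scale $\rho/2$. We get a function $\psi_y$ with values in $[0,1]$ and $\|D^k\psi_y\|\le C\rho^{-k}$ for $k=1,2$. Define
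$$\varphi=1_{\mathcal A}\,\psi_y(\tilde Hy).$$
Let $\mathcal S$ be the event that $\tilde Hy$ is within $2\rho$ of some $y'$ with $(y,y')$ admissible. It contains $\{\varphi>0\}$.

\begin{Lem}\label{weight}
We have $\liminf_{\rho\to0}\Eb\varphi>0$. Moreover, for $\rho\le s\le Cs_1$,
\begin{equation}\label{ret}
\Pb\big(\mathcal S,\ \dist(x_i,\tilde x)\le s\text{ for some }0<|i|\le2n\big)\le Cn^{d+1}s^\gamma .
\end{equation}
\end{Lem}

\begin{proof}
We show that $\mathcal A$ holds and $(y,\tilde Hy)$ is admissible with probability bounded below. Given $y_0$, the points $y$ and $\tilde Hy$ have densities at most $Cn^d1_V$, independently of $H$. After averaging over $y_0$ they have bounded densities.

By \eqref{rec} for $g_0$, one of the iterates in (i) lies in $2V$ with probability at most $CTn^{-u}\to0$. If none does, the listed points are the $g$-iterates of $y$. By \eqref{rec} for $g$, two of them are $2\delta$-close with probability at most $Cn^dT^2\delta^u\to0$.

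By Lebesgue's differentiation theorem, the Oseledets splittings of $g_0$ at $y$ and at $\tilde Hy$ approach the one at $y_0$ in probability. By the Oseledets theorem and simplicity of the spectrum, the normalized maps in (ii) approach the rank one maps determined by these splittings. By the choice of $e_1,\dots,e_d$, condition (ii) and $\mathcal A$ thus hold together with probability bounded below.

On $\mathcal S$, put $y^*=\tilde H^{-1}y'$. This point is within $C\rho$ of $y$. Its forward $g$-iterates up to time $T^+$ are the points $g_0^iy'$. Its backward $g$-iterates up to time $T^-$ are within $C\sqrt\rho$ of the points $g_0^{-i}y$. So $y^*$ is separated for $g$. Now \eqref{ret} follows from Lemma \ref{return} with $h'=\tilde H$ and radius $Cs$. We apply it to the point $\tilde x$ if $i>0$, and to the point $x_i$ if $i<0$.
\end{proof}

\subsection{The effect of the twists}

For $i\ge0$ and $k\ge1$ define
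$$D_p(i,k)=\Eb\big[\varphi\,(\ell_{t_0}-\ell_0)[-i,k]\big].$$
The substitution $\vartheta\mapsto\pi-\vartheta$ preserves $h_{\vartheta,0}$ and changes the sign of $t_0$. Therefore
\begin{equation}\label{sym}
D_p(i,k)=\tfrac12\,\Eb\big[\varphi\,(\ell_{t_0}+\ell_{-t_0}-2\ell_0)[-i,k]\big].
\end{equation}
Note that $n^C\rho^\gamma=o(\eps^2)$ for every $C$, because $2\alpha<\gamma$.

\begin{Lem}\label{onevisit}
$\Eb\big[\varphi\,(\cL_p(\hat g_1)-\cL_p(\hat g_0))\big]=\omega(\Delta)\big(D_p(n,n)+o(\eps^2)\big)$.
\end{Lem}

\begin{proof}
Let $m\le2n$. Orbit segments of length $m$ that avoid $\Delta$ contribute equally to $\Phi_m(\hat g_0)$ and $\Phi_m(\hat g_1)$. Parametrize the other segments by the time $i$ and the point $x$ of their first visit to $\Delta$. If the broken orbit does not return to $\Delta$, then by \eqref{twist} the contribution for $\hat g_\iota$ is $\ell_{\iota t_0}[-i,m-i]$. The returning orbits are controlled by \eqref{ret} with $s=C\rho$. Hence
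$$\Eb\big[\varphi\,(\Phi_m(\hat g_1)-\Phi_m(\hat g_0))\big]=\omega(\Delta)\Big(\sum_{i+k=m}D_p(i,k)+O(n^C\rho^\gamma)\Big).$$

For $k\ge n$ and $i+k<2n$ we have
$$\ell_t[-i,k+1]-\ell_t[-i,k]=\ell[1,k+1]-\ell[1,k]+R(-i,1,k,k+1).$$
The first two terms on the right do not depend on $t$. For $t=\iota t_0$, and in the absence of returns, the last term is computed along a true orbit of $\hat g_\iota$. By \eqref{R} and \eqref{ret}, its weighted mean is at most $C\rho^{-d}n^2e^{-cn^b}+n^C\rho^\gamma$ in modulus. Thus $D_p(i,k+1)=D_p(i,k)+O(n^C\rho^\gamma)$. Using $R(-i-1,-i,0,k)$ in the same way, we get $D_p(i+1,k)=D_p(i,k)+O(n^C\rho^\gamma)$ for $i\ge n$.

These two relations match each term of the sum for $m=2n-1$ with a term of the sum for $m=2n$. Only $D_p(n,n)$ is left unmatched. Now apply \eqref{local} to $\hat g_0$ and $\hat g_1$ with $m=2n$.
\end{proof}

The next lemma is the reason for introducing $\tilde H$. The probability that the long and short products disagree may be much larger than $\eps^2$. We therefore move the second difference in \eqref{sym} onto the density \eqref{gauss}.

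\begin{Lem}\label{shorten}
$D_p(n,n)=D_p(N,N)+o(\eps^2)$.
\end{Lem}

\begin{proof}
Put
$$F(t)=\ell_t[-n,n]-\ell_t[-N,N]-\ell[1,n]+\ell[1,N]-\ell[-n,0]+\ell[-N,0].$$
By \eqref{sym}, we must show that $\Eb[\varphi\,(F(t_0)+F(-t_0)-2F(0))]=o(\eps^2)$.

Observe that $F=R(-n,1,N,n)+R(-n,-N,0,N)$, and $|F|\le Cn$. We first claim that
\begin{equation}\label{F}
\Eb|F(0)|\le n^Ce^{-cN^b}.
\end{equation}
We use \eqref{three}. The two middle products lie along true $g$-orbits, and so do the junctions at times $\pm N$. For these, Proposition \ref{gap} and \eqref{angle} apply with a loss $Cn^d$ from the density. Up to bounded errors, the other two junctions are at time $0$. For them we use Lemma \ref{resample}(2) with $s\asymp e^{-c'N^b}\ge\rho$. By \eqref{rec}, time $0$ fails to be $s$-isolated with probability at most $Cn^{d+1}s^u$. This proves \eqref{F}.

Define the {\em level} of the broken orbit as the largest dyadic $s\in[C_1\rho,s_1]$ for which $0$ is $s$-isolated in $[-n,n)$. By \eqref{ret}, the orbits without a level contribute $O(n^C\rho^\gamma)$. For a cell $W$ of $\tilde H$ of scale $s$, let $\Omega_W$ be the event that the level is $s$ and $W$ is the first cell of $\tilde H$ of this scale whose core is met at step $0$.

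Fix all random choices except $G=G_W$, and suppose that step $0$ meets the core of $W$. Let $A$ be the derivative at $\tilde x$ of the preceding layers of $\tilde H$, multiplied on the right by $Dh_{\vartheta,0}(x)$. Let $S_t$ be the affine map that fixes the entry point into $W$ and has linear part $A(I+t\,v\otimes\xi)A^{-1}$. The maps $S_t$ form a volume preserving one-parameter group that does not depend on $G$.

On $\Omega_W$ no other step in $[-n,n)$ enters $W$. So replacing $G$ by $GS_t$ leaves the broken orbit unchanged and preserves $\Omega_W$, and
$$F(t;G)=F(0;GS_t).$$
Let $\varrho$ be the normalized density \eqref{gauss}. Haar measure on the group of volume preserving affine maps is bi-invariant. Hence the integral over $G$ of $\varphi1_{\Omega_W}(F(t_0)+F(-t_0)-2F(0))$ equals
\begin{equation}\label{parts}
\int1_{\Omega_W}F(0;G)\,\big[(\varphi\varrho)(GS_{t_0})+(\varphi\varrho)(GS_{-t_0})-2(\varphi\varrho)(G)\big]\,dG .
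\end{equation}

We estimate the bracket. The entry points of $y$ and $\tilde x$ into $W$ are $O(\rho)$ apart. Since $s\ge C_1\rho$, both lie in the region where the cell acts affinely. Along $GS_t$, the exit point of $y$ therefore moves linearly with speed $O(\rho)$. The later layers are bounded in $C^2$. So $t\mapsto\varphi(GS_t)$ has bounded first and second derivatives. It vanishes for all $|t|\le\eps$ unless $\mathcal S$ holds at $G$.

Away from the cutoff, the first two derivatives of $\log\varrho(GS_t)$ are $O(T^2/\eps_s)$ and $O(T^2/\eps_s^2)$. Also $|t_0|\le\eps\le\eps_s/T^2$. Hence the bracket is at most
$$C\eps^2T^4\eps_s^{-2}\,\varrho(G)\,1_{\mathcal S},$$
except when $|G-\id|$ is within $C\eps$ of $\eps_s$. These exceptional $G$ contribute at most $nT^Ce^{-T^2/2}$ to \eqref{parts}. Step $0$ meets at most $CT$ cores of $\tilde H$, so the total contribution of such terms is $o(\eps^2)$.

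Summing over $W$, we are left with
$$C\eps^2T^4\sum_ss^{-2\alpha}\,\Eb\big[|F(0)|\,1_{\mathcal S}\,1_{\{\text{level}=s\}}\big].$$
For $s=s_1$ we use \eqref{F}. If the level is $s<s_1$, there is a return within $2C_0s$, and we use \eqref{ret}. The expression is at most
$$\eps^2n^C\big(e^{2\alpha T^{b/4}-cT^{b/2}}+s_1^{\gamma-2\alpha}\big)=o(\eps^2).\qedhere$$
\end{proof}

\begin{Lem}\label{mainterm}
If $\eta_1$ is small enough, then $D_j(N,N)-D_{j-1}(N,N)\le-c\,\eps^2$ for all small $\rho$.
\end{Lem}

\begin{proof}
Suppose $\varphi>0$, and take an admissible pair $(y,y')$ with $y'$ within $\rho$ of $\tilde Hy$. For $N$ steps in each direction, the broken orbit stays within $\rho e^{CN}$ of the past of $y$ and of the future of $y'$. So it does not return to $V$ in that time. The corresponding products of derivatives differ from those in (ii) by at most $\rho^\beta e^{CN}$, which is negligible compared with their norms. Also $D\tilde H$ and $Dh_{\vartheta,0}$ tend to $I$.

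Let $P_p$ be the projection onto the span of $e_1,\dots,e_p$ along the other basis vectors. The matrix $\wedge^p(I+t\,v\otimes\xi)$ is affine in $t$, and its diagonal entry at $e_1\wedge\dots\wedge e_p$ is $1+t\,\xi(P_pv)$. Hence
$$\ell_t[-N,N]=\text{const}+\log\|M_0+tM_1\|.$$
Here the pair $(M_0,M_1)$ is $O(\eta_1)$-close to $(M_*,\xi(P_pv)M_*)$, where $M_*$ is a rank one map whose norm is bounded above and below. The operator norm is real analytic near rank one maps. So, for $|t|\le\eps$,
$$\partial_t^2\,\ell_t[-N,N]=-\xi(P_pv)^2+O(\eta_1)+o(1).$$
By the choice of $\xi$ and $v$, we have $\xi(P_{j-1}v)=0$ and $\xi(P_jv)=-z_2/\rho$. The weight $\varphi$ is independent of $(z,\vartheta)$. Thus \eqref{sym} gives
$$D_j(N,N)-D_{j-1}(N,N)=-\frac{\eps^2}2\,\Eb\varphi\cdot\Big(\Eb\big[\chi(z/\rho)^2(z_2/\rho)^2\cos^2\vartheta\big]+O(\eta_1)+o(1)\Big).$$
The expectation inside the parentheses is a positive constant. Choose $\eta_1$ small and use Lemma \ref{weight}.
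\end{proof}

\subsection{The proofs of the theorems}

\begin{proof}[Proof of Theorem \ref{general}]
Since $\bar\lambda_j=\cL_j-\cL_{j-1}$, Lemmas \ref{onevisit}, \ref{shorten} and \ref{mainterm} give
\begin{equation}\label{gain}
\Eb\big[\varphi\,(\bar\lambda_j(\hat g_1)-\bar\lambda_j(\hat g_0))\big]\le-c\,\eps^2\rho^d=-c\,\rho^{2\alpha+d}T^{-6}.
\end{equation}
On the other hand, $\hat g_\iota=g_0$ outside $V$. For $m\le n$ this implies
$$|\Phi_m(\hat g_\iota)-\Phi_m(g_0)|\le Cn^2\omega(V)\le Cn^{2-d}\to0 .$$
Apply \eqref{local} with $m=n$ and Markov's inequality. Outside an event of probability $Ce^{-cT^2}$, we get $|\bar\lambda_i(\hat g_\iota)-\bar\lambda_i(g_0)|<b_0$ for all $i$ and both $\iota$.

On $\mathcal A$ and outside this event, the only integrated exponent of $\hat g_\iota$ that can vanish is the $j$-th. By $(*)$, it almost surely does. So the left side of \eqref{gain} is $O(e^{-cT^2})$. This contradicts \eqref{gain} for small $\rho$.
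\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $r=1$, we first replace $f$ by a nearby smooth conservative map. This is possible because $C^\infty$ maps are dense in $\Diff^1_\omega(M)$ \cite{Av}. Both strong bundles have dimension at most $d-2$.

If $\dim E^u\ge\dim E^s$, apply Theorem \ref{general} to $f$. Since $r\le r_0$, the map $h\circ f$ is $C^r$ close to $f$. Otherwise apply Theorem \ref{general} to $f^{-1}$. The inverse of $h\circ f^{-1}$ is conjugate to $h^{-1}\circ f$, which is $C^r$ close to $f$ and has the required properties. Finally, partial hyperbolicity is an open condition.
\end{proof}

\noindent{\bf Remark.} A perturbation at scale $s$ whose derivative has size $s^\alpha$ changes the exponents by about $s^{2\alpha}$ per visit. This effect has to beat the recurrence of orbits in two places. Proposition \ref{gap} needs $2\alpha<d$, and Lemmas \ref{onevisit} and \ref{shorten} need $2\alpha<\gamma$. The second condition gives the bound on $r$ in Theorem \ref{main}. We have no reason to think that this bound is sharp. To reach $r=\infty$ by this method, one would have to treat orbits that visit the same cell many times, rather than discard them.

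\end{document}
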